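# Every homology class is represented by an ANR homology manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every integral homology class of every space is the image of the fundamental class of a closed oriented ANR homology manifold. Consequently, in every dimension at least 7 there is a closed ANR homology manifold whose Spivak fibration has no topological reduction. This refutes the reduction theorem asserted by Ferry and Pedersen. We also realize the Poincaré complexes of Hebestreit, Land, Weiss and Winges by homology manifolds.

## 1. Introduction

A *homology $n$-manifold* will mean a compact finite-dimensional ANR $X$ with $H_*(X,X\setminus x)\cong H_*(\mathbb R^n,\mathbb R^n\setminus 0)$ for all $x$. Such a space has a Spivak normal fibration. Must this fibration reduce to a stable topological bundle?

**Previous results.** Ferry and Pedersen asserted that it must [FP, Theorem 16.6]. Bryant, Ferry, Mio and Weinberger [BFMW] constructed non-resolvable homology manifolds. They also asserted that a Poincaré complex of dimension at least 6 is homotopy equivalent to a homology manifold if its periodic total surgery obstruction vanishes.

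Hebestreit, Land, Weiss and Winges [HLWW] showed that these two assertions are incompatible, by constructing non-reducible Poincaré complexes with vanishing periodic obstruction. They left open which assertion fails, and whether their complexes are realized by homology manifolds. The construction of [BFMW] does not decide this: as its erratum explains, it needs a reduction to get started. Land and Volpe [LV] report in 2026 that the Ferry–Pedersen statement is believed to be incorrect. To my knowledge no counterexample has been given.

The question is tied to Steenrod's problem, because a reduction yields a degree one map from a closed manifold. Thom [Th] showed that all integral homology classes of degree at most 6 are represented by manifolds, and that some classes of degree 7 are not. An odd multiple of every class is represented [CF].

**New results.**

**Theorem A.** *For every space $Y$ and every $x\in H_n(Y;\mathbb Z)$ there are an oriented homology $n$-manifold $X$ and a map $f\colon X\to Y$ with $f_*[X]=x$.*

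**Theorem B.** *For every $n\ge7$ there is a connected oriented homology $n$-manifold that receives no degree one map from a closed topological manifold. Its Spivak fibration has no topological reduction.*

**Theorem C.** *Let $A,B$ be compact simply connected PL $n$-manifolds with simply connected boundaries, $n\geq7$. Let $P=A\cup_\varphi B$, where $\varphi\colon\partial A\to\partial B$ is a homotopy equivalence. If the $2$-primary Brumfiel–Morgan classes $k^G$ and $\beta l^G$ of the Spivak fibration of $P$ vanish, then $P$ is homotopy equivalent to a homology manifold. In particular, the non-reducible complexes of [HLWW] are homotopy equivalent to homology manifolds.*

We do not prove the existence assertion of [BFMW] for arbitrary Poincaré complexes.

**Method.** The proof of Theorem C uses the $2$-primary part of Hu's prime-by-prime description of the $L$-theoretic reduction obstruction [Hu]. Following Morgan and Sullivan [MS], he measures $L$-classes by periods on $\mathbb Z/t$-manifolds. At $2$ this gives the classes of [BM], and at odd primes the periods are signatures.

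A similar separation appears in our construction. For a manifold glued to itself by a normal map, the odd part of the obstruction dies in *periodic* $L$-theory, because it is the signature class of a boundary (Lemma 3.1). We kill the $2$-primary part by building a $\mathbb Z/t$-manifold, $t$ odd, into the gluing locus (§7). We then improve the gluing map infinitely often, without ever mapping a closed manifold to the whole space.

Alternating controlled surgery with $UV^1$ approximation and passing to a limit is the idea of [BFMW]. Weinberger's suggestion that the two-patch case should be accessible is recorded in [HLWW]. The use of Tsuchiya's theorem to represent homology classes by manifolds with singularities is due to Rudyak [Ru]. Neither of the two disputed assertions is used below.

## 2. Tools

Polyhedra are compact. Manifolds are compact, oriented and PL unless stated otherwise. Normal maps have degree one and are the identity on the boundary. Their bordisms, homotopies and homotopy inverses are taken rel boundary. We collapse the side $\partial N\times I$ of a bordism, or of a cylinder $N\times I$, to $\partial N$.

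### Normal invariants

Let $L$ and $L^s$ be the periodic quadratic and symmetric $L$-spectra of $\mathbb Z$. The map $1+T\colon L\to L^s$ is an equivalence away from $2$. A closed manifold $S$ has a fundamental class $[S]_L$ in $L^s$-homology, whose image under a map is a bordism invariant.

A normal map $\varphi\colon M\to N$ of $m$-manifolds has a normal invariant $[\varphi]\in H_m(N;L)$ with the following properties [Ra, §§16–18 and Appendix B].

* **(N1)** It is invariant under normal bordism, is compatible with extending $\varphi$ by an identity map, and assembles to Wall's surgery obstruction.
* **(N2)** For closed manifolds, $(1+T)[\varphi]=\varphi_*[M]_L-[N]_L$.
* **(N3)** For $S$ closed, $[\varphi\times \mathrm{id}_S]=[\varphi]\times[S]_L$.

### Control

Let $p\colon K\to Z$ be a map to a metric space. A homotopy in $K$ has *size $\delta$* if its tracks have images of diameter at most $\delta$ in $Z$. Spaces mapping to $K$ are measured by the composite map to $Z$. A *$\delta$-equivalence over $Z$* is a homotopy equivalence admitting an inverse for which both homotopies have size $\delta$.

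A map $f\colon Y\to K$ is *$\delta$-$k$-connected over $Z$* if the following holds. Given a polyhedral pair $(C,C_0)$ with $\dim C\le k$, and maps $a\colon C\to K$ and $b\colon C_0\to Y$ with $fb=a|C_0$, the map $b$ has an extension $\bar b\colon C\to Y$ with $f\bar b\simeq a$ rel $C_0$ by a homotopy of size $\delta$. The map $f$ is $UV^1$ if it is $\delta$-2-connected over $K$ itself for every $\delta>0$.

We write $O(\delta)$ for a quantity bounded by an absolute constant times $\delta$.

**Lemma 2.1.** *For maps of polyhedra over $Z$ and $k\le2$, the following rules hold, with control $\delta$ in the hypotheses and $O(\delta)$ in the conclusions.*

(a) *Composites of $k$-connected maps are $k$-connected.*

(b) *If $gf$ is $k$-connected and $f$ is $(k-1)$-connected, then $g$ is $k$-connected.*

(c) *If $gf$ is $(k-1)$-connected and $g$ is $k$-connected, then $f$ is $(k-1)$-connected.*

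(d) *Equivalences are $k$-connected, and homotopies preserve $k$-connectedness.*

(e) *Homotopy cobase change preserves $k$-connectedness.*

*Proof.* The usual lifting proofs of (a)–(d) concatenate a bounded number of homotopies. They also use homotopy extension, which increases sizes by an arbitrarily small amount. For (e), replace the map by the inclusion into its mapping cylinder. The relative $k$-skeleton of a fine cell structure compresses into the subspace by a small homotopy. This compression passes to the pushout, and cellular approximation finishes the proof. ∎

We quote two theorems. The first is the controlled relative Bestvina–Walsh theorem, applied to the $LCC^1$ subset $\partial Y$ of a manifold $Y$.

**Theorem 2.2** ([BFM]; see also [BFMW, §4]). *Let $Y$ be a connected manifold of dimension at least $5$, and $K$ a connected polyhedron with a map to a metric space $Z$. A map $Y\to K$ that is $\delta$-2-connected over $Z$ is homotopic rel $\partial Y$ to a $UV^1$ map, by a homotopy of size $O(\delta)$ over $Z$.*

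The second spells out the controlled surgery exact sequence
$$H_{m+1}(Z;L)\to\mathcal S_{\epsilon,\delta}(N,q)\to[N,\partial N;G/TOP,*]\to H_m(Z;L).$$
In it, bordisms and homeomorphisms are topological.

**Theorem 2.3** ([PQR, Theorem 1 and §§3–5]). *Fix $m\ge6$ and a polyhedron $Z$ with a metric. For every sufficiently small $\epsilon>0$ there is $\delta>0$ with the following property. Let $N$ be any $m$-manifold and $q\colon N\to Z$ any $\delta$-2-connected map. Normal bordisms $\Gamma$ between $\epsilon$-equivalences to $N$ have obstructions $\sigma_Z(\Gamma)\in H_{m+1}(Z;L)$, additive under concatenation, and:*

* **(S1)** *A normal map $\varphi$ with $q_*[\varphi]=0$ is normally bordant to an $\epsilon$-equivalence.*
* **(S2)** *Starting from a given $\delta$-equivalence, every element of $H_{m+1}(Z;L)$ is the obstruction of a normal bordism to an $\epsilon$-equivalence.*
* **(S3)** *If $\delta$-equivalences $\varphi_0,\varphi_1$ are joined by a normal bordism with zero obstruction, then there is a homeomorphism $h$ of their sources, rel boundary, with $\varphi_1h\simeq\varphi_0$ by a homotopy of size $\epsilon$.*

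The obstruction is the class of the controlled quadratic kernel, read through the assembly isomorphism. Kernels and assembly commute with pushing forward. Hence, for a map of polyhedra $p\colon K\to Z$ and data sufficiently finely controlled over $K$,
$$\sigma_Z(\Gamma)=p_*\sigma_K(\Gamma).\tag{S4}$$

## 3. Slit manifolds

From now on $n\ge7$.

**Definition.** A *slit* consists of:

* an $n$-manifold $Q$;
* a decomposition $\partial Q=M\cup(-N)$ with $M\cap N=\partial M=\partial N$, such that $(M,\partial M)$ and $(N,\partial N)$ are 1-connected;
* a PL normal map $\varphi\colon M\to N$.

Put $\psi=\varphi\cup\mathrm{id}\colon\partial Q\to N$. The *space* of the slit is $P=Q\cup_\psi N$. Its *obstruction* $\theta\in H_{n-1}(P;L)$ is the image of $[\varphi]$.

A collar identifies $P$ with the union of $Q$ and the mapping cylinder of $\psi$, so $P$ is an $n$-dimensional polyhedron. Since $\psi_*[\partial Q]=0$ and $H_n(N)=0$, the class $[Q,\partial Q]\in H_n(P,N)$ lifts uniquely to a class $[P]\in H_n(P)$.

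**Lemma 3.1.** *The class $\theta$ is killed by a power of $2$. In particular, $\theta=0$ if $[\varphi]$ has odd order.*

*Proof.* Apply (N2) to the normal map $\varphi\cup\mathrm{id}$ from $\partial Q$ to the double $DN$, and push forward along $DN\to N\to P$. Both $\partial Q\to P$ and $DN\to P$ are null-bordant, by $Q$ and $N\times I$ respectively. Thus $(1+T)\theta=0$. ∎

The next lemma enlarges a slit without changing $P$ or $\theta$.

**Lemma 3.2.** *Let $p\colon P\to Z$ be a map. Suppose that $\partial M\to M$ and $\partial N\to N$ are $\delta$-1-connected over $Z$. Then $Q\to P$ is $O(\delta)$-2-connected over $Z$. Moreover, there is a slit $(Q_1,M_1,N_1,\varphi_1)$ with the same space, of the form*
$$M_1=M\cup F,\qquad N_1=N\cup F,\qquad\varphi_1=\varphi\cup\mathrm{id}_F,$$
*such that the maps from $\partial N_1$, $N_1$ and $Q_1$ to $P$ are $O(\delta)$-2-connected over $Z$.*

*Proof.* All connectivity statements have control $O(\delta)$ over $Z$, and letters refer to Lemma 2.1. Triangulations are chosen so fine, and collars and regular neighbourhoods so thin, that the associated deformations have size $\delta$.

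By (e), $N\to\partial Q$ is 1-connected. It is a section of $\psi$, so $\psi$ is 2-connected by (b). Hence $Q\to P$ is 2-connected by (e).

Let $Q^-$ be the complement in $Q$ of an open collar of $M$, and put $N^-=N\cap Q^-$. Let $J$ be the union of $N^-$ and the 2-skeleton of a triangulation of $(Q^-,N^-)$. Choose a regular neighbourhood $R$ of $J$ in $Q$ with $R\cap\partial Q=N$. Put $R'=\overline{Q\setminus R}$ and $G=R\cap R'$, so that
$$\partial R=N\cup G,\qquad \partial R'=M\cup G.$$
The map $R\to Q$ is 2-connected by cellular approximation. A 2-complex can be pushed off $J$ by general position, so $G\to R$ and $R'\to Q$ are 2-connected.

Push the 2-skeleton of a triangulation of $G$ into the interior of $G$. Let $W$ be a regular neighbourhood of it there, and put $F=\overline{G\setminus W}$. For the same reasons as before, $W\to G$, $\partial W\to W$ and $F\to G$ are 2-connected.

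Cut $Q$ along $F$; that is, put $Q_1=R\cup_W R'$. Its boundary is $(M\cup F)\cup_{\partial W}(N\cup F)$, and gluing by $\varphi_1$ recovers $P$. We check the three maps.

* The map $\partial N_1=\partial W\to W\to G\to R\to Q\to P$ is 2-connected by (a).
* By (c), applied to $\partial W\to F\to G$, the map $\partial W\to F$ is 1-connected. So are $F\to N_1$ and $F\to M_1$, by (e). Thus we have a slit, and $N_1\to P$ is 2-connected by (b).
* By (c), applied to $W\to R'\to Q$, the map $W\to R'$ is 1-connected. Hence so is $R\to Q_1$, by (e). Thus $Q_1\to P$ is 2-connected by (b). ∎

## 4. Improving the control

Let $P$ be the space of a slit and $Z$ a connected polyhedron with a metric. Call $p\colon P\to Z$ *$\delta$-good* if:

1. $\varphi$ is a $\delta$-equivalence over $Z$;
2. the induced maps from $\partial N$, $N$ and $Q$ to $Z$ are $UV^1$;
3. $p_*\colon H_n(P;L)\to H_n(Z;L)$ is onto.

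**Proposition 4.1.** *Given $Z$ and $\epsilon>0$, there is $\delta=\delta(Z,\epsilon)\in(0,\epsilon]$ with the following property. Suppose that $\theta=0$ and that $p\colon P\to Z$ is $\delta$-good. Then for every metric on $P$ and every $\eta>0$ there are a slit with zero obstruction and space $P'$, and an $\eta$-good map $p'\colon P'\to P$, such that $p'$ is an $\epsilon$-equivalence over $Z$ and $p'_*[P']=[P]$.*

*Proof.* Fix a small $\epsilon_1>0$, and let $\delta_1$ be given by Theorem 2.3 for $Z$, $\epsilon_1$ and $m=n-1$. Choose $\delta\le\epsilon_1$ so small that all quantities $O(\delta)$ below are less than $\delta_1$. This choice does not depend on the slit.

*Step 1: a new control map.* By Lemma 2.1(c),(d), the maps $\partial N\to N$ and $\partial M\to M$ are $O(\delta)$-1-connected over $Z$. So Lemma 3.2 applies. Its first assertion and Lemma 2.1(b) show that $p$ is $O(\delta)$-2-connected.

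Replace the slit by the enlarged one, keeping the notation. The gluing map is still a $\delta$-equivalence over $Z$. Apply Theorem 2.2 to $\partial N\to P$, extend the homotopy over $N$, and apply the theorem again rel $\partial N$. This deforms the inclusion $N\to P$, by a homotopy of size $O(\delta)$ over $Z$, to a map $q$ such that $q$ and $q|\partial N$ are $UV^1$.

The map $pq$ is $O(\delta)$-2-connected. It is $O(\delta)$-close to $p|N$, so $\varphi$ is an $O(\delta)$-equivalence with respect to $pq$.

*Step 2: a new gluing map.* We have $q_*[\varphi]=\theta=0$. By (S1) over $P$, there is a normal bordism $\Gamma$ from $\varphi$ to an equivalence that is as finely controlled over $P$ as we wish. By condition 3, choose $\tau\in H_n(P;L)$ with
$$p_*\tau=-\sigma_Z(\Gamma).$$
By (S2) over $P$, continue $\Gamma$ by a bordism $\Gamma'$ with $\sigma_P(\Gamma')=\tau$. The constants in (S2) do not depend on $\tau$, so the far end $\varphi'$ can also be made as finely controlled over $P$ as we wish.

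By (S4), $\sigma_Z(\Gamma\cup\Gamma')=0$. By (S3) over $Z$, we may therefore identify the source of $\varphi'$ with $M$. After a PL approximation we have a map $\varphi'\colon M\to N$ with two properties:

* it is an $\eta$-equivalence over $P$, with respect to $q$;
* it is homotopic to $\varphi$ rel boundary, with size $O(\epsilon_1)$ over $Z$.

*Step 3: the new space.* Let $P'$ be the space of $(Q,M,N,\varphi')$. Running the homotopy between the gluing maps along a thin collar of $\partial Q$ defines a map $e\colon P'\to P$. It is the identity on $N$ and preserves fundamental classes. The reversed homotopy defines an inverse, so $e$ is an $O(\epsilon_1)$-equivalence over $Z$. The map $Q\to P$ induced by $e$ is homotopic to the quotient map with size $O(\epsilon_1)$.

Extend the homotopy of Step 1 to deform $e$ until $e|N=q$. The induced map $Q\to P$ is still $O(\epsilon_1)$-2-connected over $Z$. Use Theorem 2.2 to deform it, rel $\partial Q$, to a $UV^1$ map.

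The resulting map $p'\colon P'\to P$ is an $O(\epsilon_1)$-equivalence over $Z$ and satisfies conditions 1 and 2. It is a homotopy equivalence, so it satisfies condition 3. It carries the new obstruction to $q_*[\varphi']=0$, so that obstruction vanishes. Taking $\epsilon_1$ small enough completes the proof. ∎

## 5. Passing to the limit

**Proposition 5.1.** *Suppose that $\theta=0$ and that $P$ has a $\delta(Z,1)$-good map to some $Z$. Then there are an oriented homology $n$-manifold $X$ and a homotopy equivalence $X\to P$ carrying $[X]$ to $[P]$.*

*Proof.* Put $K_0=Z$ and $K_1=P$, with the given map $p_0$. Once $p_i\colon K_{i+1}\to K_i$ has been constructed, give $K_{i+1}$ the metric
$$d_{i+1}(x,y)=d_i(p_ix,p_iy)+2^{-i}\rho(x,y),$$
where $\rho$ is any compatible metric of diameter at most 1.

By Proposition 4.1 we can choose, inductively for $i\geq 1$, a map $p_i\colon K_{i+1}\to K_i$ that is $\delta(K_i,2^{-i})$-good and is a $2^{1-i}$-equivalence over $K_{i-1}$. Let $s_i$ be its inverse. By the choice of metrics, the homotopies $p_is_i\simeq\mathrm{id}$ and $s_ip_i\simeq\mathrm{id}$ have size $O(2^{-i})$ in $d_i$ and $d_{i+1}$.

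Let $X=\varprojlim K_i$, with projections $\pi_i$ and metric $d=\lim d_i$. It is compact and has dimension at most $n$. Also
$$0\le d(x,y)-d_i(\pi_ix,\pi_iy)\le2^{1-i}.$$

*$X$ is an ANR.* Fix $i\geq1$ and $l$, and consider for large $j$ the maps
$$p_l\cdots p_j\,s_j\cdots s_i\colon K_i\to K_l.$$
The $p$'s do not increase distances, so consecutive maps in this sequence are homotopic with size $O(2^{-j})$. The uniform limits define maps $g_i\colon K_i\to X$ with $g_i=g_{i+1}s_i$. Concatenating the homotopies gives $\pi_ig_i\simeq\mathrm{id}$ with size $O(2^{-i})$. In particular,
$$d(g_ix,g_iy)\le d_i(x,y)+O(2^{-i}).\tag{1}$$

Put $h_i=g_i\pi_i=g_{i+1}(s_ip_i)\pi_{i+1}$. These maps converge uniformly to $\mathrm{id}_X$. By (1), $h_i\simeq h_{i+1}$ with size $O(2^{-i})$. Hence
$$h_i\simeq\mathrm{id}_X\quad\text{with size }O(2^{-i}).\tag{2}$$
So $X$ is $\epsilon$-dominated by polyhedra for every $\epsilon>0$, and it is an ANR by Hanner's theorem [Ha]. Each $\pi_i$, $i\ge1$, is a homotopy equivalence. Define $[X]$ by $\pi_{i*}[X]=[K_i]$.

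*The $K_i$ satisfy approximate duality.* Consider sequences $(F_i)$ of covariant functors from the open subsets of $X$ to abelian groups. Call such a sequence *negligible* if there are $r_i\to0$ such that $F_i(U)\to F_i(U^{r_i})$ is always zero. Here $U^r$ is the open $r$-neighbourhood of $U$. Negligible sequences form a Serre subcategory, and we work in the quotient abelian category.

Put $U_i=g_i^{-1}U$. Let $Q_U,M_U,N_U$ be the preimages of $U_i$ in the pieces of the slit defining $K_i$. Cap product with $[K_i]$ gives a map of long exact sequences, up to sign:
$$\begin{array}{ccccc}
H^k_c(U_i\setminus N)&\to&H^k_c(U_i)&\to&H^k_c(N_U)\\
\downarrow&&\downarrow{\scriptstyle D_i}&&\downarrow\\
H_{n-k}(U_i\setminus N)&\to&H_{n-k}(U_i)&\to&H_{n-k}(U_i,U_i\setminus N).
\end{array}$$
The left map is Poincaré duality for an open manifold.

The space $U_i$ is the homotopy pushout of $Q_U\leftarrow\partial Q_U\to N_U$, and the second map is a retraction. So the lower right group is
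$$H_{n-k-1}(\partial Q_U,N_U)=H_{n-k-1}(M_U,\partial M_U).$$
Under this identification the right map is $a\mapsto\pm\varphi^*a\cap[M]$. Its composite with $\varphi_*$ is Lefschetz duality for $N_U$.

By (1), the gluing map of $K_i$ is an $O(2^{-i})$-equivalence over $X$. So $\varphi_*$ is invertible in the quotient category. By the five lemma, so is $(D_i)$.

*$X$ satisfies duality.* Let $D$ denote cap product with $[X]$. Then $D_i$ factors as
$$H^k_c(U_i)\xrightarrow{\pi_i^*}H^k_c(h_i^{-1}U)\xrightarrow{D}H_{n-k}(h_i^{-1}U)\xrightarrow{\pi_{i*}}H_{n-k}(U_i).$$
Let $r=O(2^{-i})$ exceed the size of the homotopy (2).

A class killed by $\pi_{i*}$ is killed by $h_{i*}$, so it dies in $U^r\subset h_i^{-1}(U^{2r})$. Thus $\pi_{i*}$ has negligible kernel.

A class in $H^k_c(h_i^{-1}U)$ extends to a class $a\in H^k_c(U^r)$. By (2), $a$ agrees with $h_i^*a=\pi_i^*g_i^*a$ in $H^k_c(U^{2r})$, hence in $H^k_c(h_i^{-1}(U^{3r}))$. Thus $\pi_i^*$ has negligible cokernel.

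Since the composite is invertible in the quotient category, all three factors are invertible there. Therefore, for every open $U$ and every $r>0$, the kernel and cokernel of $D\colon H^k_c(U)\to H_{n-k}(U)$ die on passing to $U^r$.

Now exhaust any open set $V$ by open sets with closure in $V$. Both functors commute with this increasing union, so $D$ is an isomorphism on $V$. Comparing $V=X\setminus x$ with $V=X$ gives $H_{n-k}(X,X\setminus x)\cong H^k(\{x\})$, generated for $k=0$ by $[X]$. ∎

## 6. Realizing slits

**Theorem 6.1.** *Let $P$ be the space of a slit.*

(a) *If $\varphi$ is a homotopy equivalence, $P$ is simply connected and $\theta=0$, then $P$ is homotopy equivalent to a homology $n$-manifold.*

(b) *If $[\varphi]$ has odd order, then $[P]$ is the image of the fundamental class of an oriented homology $n$-manifold.*

*Proof.* (a) Apply Lemma 3.2 with $Z$ a point. Then $\partial N$, $N$ and $Q$ are simply connected, so $P\to\mathrm{pt}$ is $\delta$-good for every $\delta$. Apply Proposition 5.1.

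(b) We may assume that $P$ is connected. A connected PL normal bordism $\Gamma$ from $\varphi$ to a homotopy equivalence $\varphi'$ defines a new slit, with $Q'=Q\cup_M\Gamma$. The map $\Gamma\to N$ induces $e\colon P'\to P$ with $e_*[P']=[P]$. This operation and Lemma 3.2 both preserve the odd order hypothesis. By Lemma 3.1, every slit below therefore has zero obstruction.

First apply Lemma 3.2 with $Z$ a point, so that $\pi_1N\cong\pi_1P$. The Wall obstruction of $\varphi$ is now the assembly of $\theta=0$. By PL surgery and the operation just described, we may assume that $\varphi$ is a homotopy equivalence.

Apply Lemma 3.2 again. By Theorem 2.2, deform $N\to P$ to a map $q$ such that $q$ and $q|\partial N$ are $UV^1$. Fix a metric on $P$. By (S1) there is a topological normal bordism $\Gamma$ from $\varphi$ to a $\delta(P,1)$-equivalence $\varphi'$ over $P$.

The stable normal bundle of $\Gamma$ is pulled back from a PL bundle over $N$. Hence the PL structure on $M$ extends over $\Gamma$ [KS], and we may take $\varphi'$ to be PL. By surgery in the interior, arrange that $\Gamma$ is connected and $\pi_1\Gamma\cong\pi_1N$.

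Form $e\colon P'\to P$. The inclusion $Q\to Q'$ is 1-connected, so $Q'\to P$ is 2-connected. By Theorem 2.2 we can deform $e$ so that it equals $q$ on $N$ and is $UV^1$ on $Q'$.

It remains to check that $e$ is onto on $H_n(-;L)$. The cofibre of $Q\to P'$ is $\Gamma/\partial\Gamma$. Since $\varphi$ is a homotopy equivalence, the cofibre of $Q\to P$ is $(N\times I)/\partial(N\times I)$. The map between these cofibres comes from a degree one normal map. It has a stable section, the Umkehr map, so it is onto in $L$-homology. Comparing the two long exact sequences, with the identity on $H_*(Q;L)$, shows that $e_*$ is onto.

Thus $e$ is $\delta(P,1)$-good, and Proposition 5.1 applies to $P'$. ∎

**Proof of Theorem C.** Deform $\varphi$ to a PL map that identifies a disc $D\subset\partial A$ with a disc in $\partial B$ and preserves the complements. Then $P$ is the space of a slit with $Q=A\cup_DB$, whose gluing map is a homotopy equivalence. Its obstruction $\theta$ is the image of $[\varphi]\in H_{n-1}(\partial B;L)$.

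Let $o$ be the obstruction to lifting the normal $L$-orientation of the Spivak fibration to a symmetric one. It lies in the $L\langle1\rangle$-cohomology of the Thom spectrum. The manifold structures give lifts over $A$ and over $B$. Their difference over $\partial B$ is Spanier–Whitehead dual to the connective normal invariant of $\varphi$ [Ra, §§16–18].

So $o$ is the Mayer–Vietoris coboundary of this difference. That coboundary is dual to the inclusion $\partial B\to P$. Hence $\theta$ is, up to sign, the image in periodic $L$-homology of the dual of $o$.

At the prime 2, the components of $o$ are $k^G$ and $-\beta l^G$ times the Thom class [Hu, §§4.2, 4.4]. So $\theta$ vanishes at 2. By Lemma 3.1, $\theta=0$, and Theorem 6.1(a) applies.

The complexes of [HLWW] are simply connected total spaces of spherical fibrations over smooth framed manifolds, pulled back from odd-order Moore spaces. It is shown there that they have $\pi$-$\pi$ two-patch structures, obtained by cutting the base along an inverse image of the equator of the Moore space. The patches are products of smooth manifolds with a sphere. The Spivak fibration is also pulled back from the Moore space, so its 2-primary classes of positive degree vanish. ∎

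## 7. Steenrod's problem

Fix an odd prime $\ell$ and put $4k=2\ell-2$. Let $V$ be a closed, simply connected, smooth, almost parallelizable $4k$-manifold of least positive signature. For $\ell=3$, take a K3 surface.

By [MK], the signature of $V$ is a power of 2 times $(2^{2k-1}-1)\,|\mathrm{num}(B_{2k}/4k)|$. Its only nonzero Pontryagin number is a multiple of the denominator of $B_{2k}/4k$. By the theorems of Fermat and von Staudt, the signature is prime to $\ell$ and all Pontryagin numbers are divisible by $\ell$.

Let $E$ be the $\ell$-localization of the cofibre of multiplication by $V$,
$$\Sigma^{4k}MSPL\to MSPL.$$
Let $u\colon E\to H=H\mathbb Z_{(\ell)}$ be its Thom class. The following is a variant of Rudyak's theorem [Ru].

**Lemma 7.1.** *The map $u$ has a section.*

*Proof.* Homology has coefficients in $\mathbb F_\ell$ in this proof. The ring $\pi_*MSO_{(\ell)}$ is an evenly graded domain. So $MSO_{(\ell)}/V$ has a unital product in $MSO_{(\ell)}$-modules [EKMM, V.4.1]. By base change $E$ has a unital product, and $u$ is multiplicative.

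*Step 1: $u$ is onto in homology.* The image of $u_*$ is a subalgebra of
$$H_*H=\mathbb F_\ell[\bar\xi_1,\bar\xi_2,\dots]\otimes\Lambda(\bar\tau_1,\bar\tau_2,\dots).$$
Tsuchiya proved that the annihilator of the Thom class of $MSPL$ in the Steenrod algebra is the left ideal generated by the Milnor primitives $\mathsf Q_0,\mathsf Q_1$ [Ts, Theorem 4-1]. So the image contains every generator except possibly $\bar\tau_1$. As $\bar\tau_1$ spans $H_{4k+1}H$, it suffices to show that $\mathsf Q_1u\ne0$.

The spectrum $MSO_{(\ell)}$ is a wedge of suspensions of $BP$. So $\pi_{4k}MSO_{(\ell)}$ has a basis consisting of $v_1$ and the bottom classes of the summands $\Sigma^{4k}BP$. The mod $\ell$ Hurewicz image of $V$ vanishes, so its coordinates on those bottom classes are divisible by $\ell$. Its signature shows that $V$ is not divisible by $\ell$. Its $v_1$-coordinate is therefore a unit.

The operation $\mathsf Q_1$ detects $v_1$. Hence, in $MSO_{(\ell)}\cup_Ve^{4k+1}$, it carries the Thom class to a unit multiple of the class of the new cell. That class is nonzero because the mod $\ell$ Hurewicz image of $V$ vanishes. This spectrum maps to $E$ compatibly with Thom classes, so $\mathsf Q_1u\neq0$.

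*Step 2: the Postnikov invariants of $E$ vanish.* Suppose inductively that $F=\tau_{<j}E$ is a product of Eilenberg–Mac Lane spectra, where $j\ge1$. The product of $E$ induces compatible pairings of $E$ with $F$ and its connective covers. Thus $H_*F$ has a finite filtration, stable under $H_*E$, with quotients $H_*(\Sigma^iH\pi_iE)$ for $i<j$.

On each quotient $H_*E$ acts through $H_*H$, and the quotient is generated in degrees $i$ and $i+1$. By Step 1, $H_*F$ is generated over $H_*E$ in degrees at most $j$. In those degrees $H_*E\to H_*F$ is onto, so it is onto in all degrees. Equivalently, $E\to F$ induces an injection on mod $\ell$ cohomology.

For $m\ge j+1$, the group $H^m(F;\mathbb Z_{(\ell)})$ is killed by $\ell$, by Cartan's calculation for Eilenberg–Mac Lane spectra. So it injects into $H^m(F;\mathbb F_\ell)$, and hence into $H^m(E;\mathbb F_\ell)$.

The next Postnikov invariant has degree $j+1$ and vanishes on $E$. Its components with coefficients in $\mathbb Z_{(\ell)}$ are therefore zero. For a component with coefficients in $\mathbb Z/\ell^r$, the integral Bockstein is zero for the same reason. So the component lifts to an integral class. The mod $\ell$ reduction of this lift vanishes on $E$, so the lift is zero.

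This completes the induction. Thus $E$ is a product of Eilenberg–Mac Lane spectra, and $u$ splits. ∎

**Proof of Theorem A.** We may assume that $Y$ is a polyhedron and, by Thom's theorem, that $n\ge7$. The integers $a$ such that $ax$ is represented by a homology manifold form an ideal. This ideal contains an odd number [CF]. It suffices to show that for each odd prime $\ell$ it contains a number prime to $\ell$.

By [Ba], $E_n(Y)$ is the $\ell$-localized bordism group of the following data: a PL $n$-manifold $A$, an identification $\partial A=V\times S$, and a map $A\to Y$ whose restriction to $\partial A$ factors through $S$. The map $u$ takes this cycle to the image of the fundamental class of $A\cup_{\partial A}S$.

The class $[S\to Y]\in\Omega^{PL}_{n-4k-1}(Y)$ is annihilated by $V$. It is therefore torsion, because $\Omega^{PL}_*(Y)\otimes\mathbb Q$ is free over the domain $\Omega^{PL}_*\otimes\mathbb Q$.

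Use Lemma 7.1 and multiply by a suitable integer prime to $\ell$. We obtain a cycle representing $ax$, with $\ell\nmid a$, for which $[S\to Y]$ has order $t$ a power of $\ell$. If $S$ is empty, we are done. Otherwise choose a manifold $\bar S$ over $Y$ whose boundary is $t$ copies of $S\to Y$. This is a $\mathbb Z/t$-manifold with Bockstein $S$.

Write $V=V_0\cup D^{4k}$. Since $V_0$ is parallelizable, there is a normal map $c\colon V_0\to D^{4k}$. Put
$$M_0=V_0\times S,\qquad N_0=D^{4k}\times S,\qquad F=D^{4k-1}\times\bar S.$$
Choose $t$ disjoint, coherently oriented discs in $S^{4k-1}$. Use them to attach $F$ along $D^{4k-1}\times\partial\bar S$ to $\partial M_0=\partial N_0=S^{4k-1}\times S$. Define
$$M=M_0\cup F,\qquad N=N_0\cup F,\qquad\varphi=(c\times\mathrm{id}_S)\cup\mathrm{id}_F,$$
$$Q=A\cup_{N_0\times0}(N\times I).$$
Then $\partial Q=M\cup(N\times1)$.

The pair $(M,\partial M)$ is built from $(D^{4k-1},\partial)\times\bar S$ and $(V_0,\partial)\times S$, so it is 1-connected. The same holds for $(N,\partial N)$. We therefore have a slit.

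The map $A\to Y$ extends over $N\times I$ through the projection to $N$, and it descends to the space $P$ of the slit. The resulting map factors through $A\cup_{\partial A}N$. There the image of $[P]$ is the unique lift of $[A,\partial A]$, since $H_n(N)=0$. Hence $[P]$ maps to $ax$.

By (N1) and (N3), $[\varphi]$ is the image of $[c]\times[S]_L$ in $H_{n-1}(N;L)$. The manifold $\bar S\subset N$ shows that $t$ copies of $S\to N$ bound. Thus $t[\varphi]=0$. Since $t$ is odd, Theorem 6.1(b) represents $[P]$, and hence $ax$, by a homology manifold. ∎

**Proof of Theorem B.** Thom found a 3-torsion class $x$ of degree 7, in a product $Y$ of two lens spaces, that is not represented by a smooth manifold [Th]. The groups $\pi_i(TOP/O)$ are finite of order prime to 3 for $i\le9$. So $\Omega^{SO}_7(Y)\to\Omega^{STOP}_7(Y)$ is an isomorphism at 3, and $x$ is not represented by a topological manifold either.

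By Theorem A, $x$ is represented by a homology manifold. Some component $X$ of it must then receive no degree one map from a closed topological manifold. For $n>7$ the same holds for $X\times S^{n-7}$: given such a map, the transverse preimage of a point of $S^{n-7}$ would map to $X$ with degree one.

A topological reduction of the Spivak fibration would give a degree one normal map from a closed topological manifold, by topological transversality [KS]. So none of these homology manifolds has a reduction. ∎
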